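\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\osc}{osc}
\title[Rigid subgroups and weighted $L^2$-(co)homology]{Rigid special subgroups and weighted $L^2$-(co)homology of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

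\begin{document}

\begin{abstract}
We give a closed formula for the first weighted $L^2$-Betti number of every finitely generated Coxeter group at every multiparameter $\Q\geq\one$. This includes the ordinary first $L^2$-Betti number, and it determines all the Betti numbers in this range when the nerve is a graph. The formula comes from a decomposition valid for all $\Q$: in degrees two and higher, the weighted $L^2$-Betti numbers are the sums of those of the maximal special subgroups with no weighted $L^2$-(co)homology in degrees zero and one. As applications we prove the Davis--Okun conjecture on flag triangulations of surfaces in every genus, and the Weighted Singer Conjecture in dimensions three and four without restrictions on the nerve.
\end{abstract}
\maketitle

\section{Introduction}
Let $(W,S)$ be a Coxeter system with $S$ finite, nerve $L$ and Davis complex $\Sigma_L$. A positive multiparameter $\Q$ determines weighted $L^2$-Betti numbers $L^2_\Q b_k(\Sigma_L)$, introduced in \cite{Dymara,DDJO}. At $\Q=\one$ they are the $L^2$-Betti numbers of $W$, and at integral $\Q$ they are those of buildings of type $(W,S)$. They were computed in \cite{DDJO} when $\Q$ or $\Q^{-1}$ lies in the closure of the region of convergence of the growth series. Between these two ranges, even the first Betti number has been found only for special families.

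Mogilski \cite{M1} proved that $L^2_\Q b_1(\Sigma_L)=0$ for $\Q\geq\one$ when $L$ is the one-skeleton of a cellulated generalized homology sphere whose $2$-cells are Euclidean, and also for quasi-L\'anner and certain $2$-spherical groups. Further vanishing theorems appear in \cite{M2,MS}. At $\Q=\one$, the two-dimensional Coxeter groups with vanishing second $L^2$-Betti number are characterized by the work of Jaikin-Zapirain--Linton \cite{JL} and Fisher--Linton--S\'anchez-Peralta \cite{FLS}. Avramidi--Okun--Schreve \cite{AOS} recently computed the $L^2$-Betti numbers of the right-angled groups whose nerve is a torus or a projective plane. To our knowledge no general formula was available, even for right-angled groups at $\Q=\one$.

In this article we do the following.
\begin{itemize}
\item We decompose the weighted $L^2$-(co)homology of an arbitrary Coxeter group, for arbitrary $\Q$, along a canonical family of special subgroups.
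\item We compute $L^2_\Q b_1(\Sigma_L)$ for $\Q\geq\one$, with no hypothesis on the nerve or its labels.
\item We apply the formula to graphs, spheres and surfaces.
\end{itemize}

Section 2 fixes notation and proves a spectral gap. Section 3 constructs a compactification from functions of finite energy and studies how walls meet in it. Section 4 proves the decomposition, and Section 5 contains the computations.

For $T\subseteq S$ let $b_k(T)$ be the $k$-th weighted $L^2$-Betti number of $W_T$, so that $b_k(S)=L^2_\Q b_k(\Sigma_L)$. The weighted Euler characteristic of $W_T$ is the reciprocal of its growth series, regarded as a rational function:
\begin{equation}\label{eq:chi}
\chi_\Q(T)=\sum_{U\subseteq T\text{ spherical}}\frac{(-1)^{|U|}}{W_U(\Q^{-1})}.
\end{equation}
Call $T$ \emph{rigid} if $b_0(T)=b_1(T)=0$. A \emph{cluster} is a maximal rigid subset of $S$.

\begin{theorem*}[Theorem \ref{thm:decomp}]
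For every $(W,S)$ and every $\Q$,
$$b_k(S)=\sum_C b_k(C)\quad(k\geq2),\qquad b_1(S)=b_0(S)+\sum_C\chi_\Q(C)-\chi_\Q(S),$$
where $C$ runs over the clusters.
\end{theorem*}

For $\Q\geq\one$ the clusters can be eliminated from the answer. Let $\cC$ be a possibly empty family of non-spherical subsets of $S$, any two of which have spherical intersection. Form $L_\cC$ from $L$ by adding the full simplex on each member of $\cC$. We call $\cC$ \emph{admissible} if no full subcomplex of $L_\cC$ has homology in degree $\geq2$, over any field. This is a finite condition which depends only on the unlabeled nerve.

\begin{theorem*}[Theorem \ref{thm:formula}]
If $W$ is infinite and $\Q\geq\one$, then
$$L^2_\Q b_1(\Sigma_L)=\max_{\cC\ \mathrm{admissible}}\Big(\sum_{C\in\cC}\chi_\Q(C)-\chi_\Q(S)\Big).$$
\end{theorem*}

When $L$ is a graph this gives all the Betti numbers, for any graph and any labels. The first main theorem of \cite{M1} is a special case (Remark \ref{rem:recover}). Another special case is the following.

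\begin{theorem*}[Theorem \ref{thm:pseudo}]
If $L$ is a closed pseudomanifold of dimension at least $2$ and $\Q\geq\one$, then $L^2_\Q b_1(\Sigma_L)=0$.
\end{theorem*}

This implies the Weighted Singer Conjecture in dimensions three and four (Corollary \ref{cor:singer}). It also implies the conjecture of Davis and Okun \cite[Conjecture 11.5.1]{DO} that a flag triangulation of a surface of genus $g$ has $b_2=g$ and no other $L^2$-homology (Corollary \ref{cor:surface}).

Two questions remain. For $\Q\not\geq\one$ the decomposition holds, but we do not have a closed criterion for a subset to be rigid. And for $n\geq5$ we obtain only the two outermost degrees of the Weighted Singer Conjecture.

Several ideas in the proof have precedents. Our compactification is a version of Royden's \cite{Soardi}. Bourdon and Kleiner \cite{BK} used reflections to show that certain subsets of the boundary of a hyperbolic Coxeter group are parabolic limit sets, which suggested Proposition \ref{prop:walls}. Proposition \ref{prop:vanish} is analogous to the vanishing of higher $\ell^p$-cohomology above the conformal dimension \cite{Bourdon}. The proof of the four-dimensional Singer conjecture in \cite{OAI} shows that a boundary built from finite-energy functions has dimension at most one, and the admissibility of the clusters is a statement of the same kind. Finally, our terminology and the shape of the formula come from the rigidity theory of graphs \cite{LY,CJT}. None of these results is used in the proofs.

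\section{Preliminaries}

\subsection{Walls.} General references are \cite{Davis,DDJO}. We refer to elements of $W$ as \emph{chambers}. The wall $H$ of a reflection divides $W$ into half-spaces $H^+\ni1$ and $H^-$. The wall of $s\in S$ is $H_s$, so $H_s^-=\{w\mid l(sw)<l(w)\}$.

For $T\subseteq S$ put $\Omega_T=\bigcap_{s\in T}H_s^+$. Every $u\in W$ is uniquely $w\rho_T(u)$ with $w\in W_T$ and $\rho_T(u)\in\Omega_T$, and the lengths add. The set $\Omega_T$ lies on the positive side of each wall of $W_T$, and $W_T$ lies on the positive side of every other wall. By Deodhar's lemma,
\begin{equation}\label{eq:deodhar}
\rho_T(us)\in\{\rho_T(u),\rho_T(u)s\}\qquad(s\in S).
\end{equation}

A wall $H$ is \emph{elementary} if no other wall $H'$ satisfies $H^-\subseteq H'^-$. Each $H_s$ is elementary. Brink and Howlett \cite{BH} proved that there are only finitely many elementary walls.

\subsection{Growth series.} A multiparameter is a tuple $\Q=(q_s)_{s\in S}$ of positive numbers, equal on conjugate generators. Let $q_w$ be the product of the $q_s$ along a reduced word for $w$. Call $T$ \emph{summable} if $W_T(\Q)=\sum_{w\in W_T}q_w$ is finite. For $\Q\geq\one$ this means that $T$ is spherical.

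We say that $\Q$ is \emph{generic} if for each $T$, either $W_T(\lambda\Q)<\infty$ for some $\lambda>1$, or $W_T(\lambda\Q)=\infty$ for some $\lambda<1$. All but finitely many positive multiples of any $\Q$ are generic. Moreover $\Q$ is generic if $\Q>\one$, by which we mean that every $q_s>1$.

\subsection{Hecke--von Neumann algebras.} For a function $f$ on $W$ and $w\in H_s^+$, put
$$(a_sf)(w)=(a_sf)(sw)=\frac{f(w)+q_sf(sw)}{1+q_s},$$
and define $fa_s$ symmetrically. These formulas give commuting left and right actions of the Hecke algebra on all functions. In its standard basis, $a_s=(1+e_s)/(1+q_s)$ and $(e_wf)(1)=q_wf(w^{-1})$.

Let $L^2$ be the space of functions with $\sum q_wf(w)^2<\infty$, and let $\cN\subseteq L^2$ be the Hecke--von Neumann algebra. It acts on $L^2$ from both sides, and each action is the commutant of the other. For summable $T$, the function $a_T=1_{W_T}/W_T(\Q)$ is a projection in $\cN$, and
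\begin{equation}\label{eq:average}
(a_Tf)(u)=\frac1{W_T(\Q)}\sum_{w\in W_T}q_wf(w\rho_T(u)).
\end{equation}
For other $T$ set $a_T=0$. In both cases $A_T=L^2a_T$ is the space of right $W_T$-invariant elements of $L^2$.

All cohomology of Hilbert $\cN$-modules below is reduced. We use the standard properties of von Neumann dimension: it is faithful, it is preserved by induction from special subgroups, and it is additive on the weakly exact cohomology sequence of a short exact sequence of complexes. The numbers $b_k(T)$ can be computed from either the simplicial structure or the Coxeter cellulation of the Davis complex. We also need these facts.

\begin{theorem}[\cite{Dymara,DDJO}]\label{thm:known}
\begin{enumerate}
\item $b_0(T)\neq0$ if and only if $T$ is summable, and in that case $b_k(T)=0$ for $k>0$.
\item $\sum_k(-1)^kb_k(T)=\chi_\Q(T)$.
\item Each $b_k(T)$ is a continuous function of $\Q$ \cite[Theorem 7.7]{DDJO}.
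\end{enumerate}
\end{theorem}

\subsection{A spectral gap.} Put $\Delta_T=\sum_{s\in T}(1-a_s)$. The \emph{energy} of a function $\phi$ on $W_T$ is
$$\mathcal E_T(\phi)=\sum_{w\in W_T}\sum_{s\in T}q_w|\phi(ws)-\phi(w)|^2.$$
For $\phi\in L^2(W_T)$ it is comparable to $\langle\phi\Delta_T,\phi\rangle$.

\begin{lemma}\label{lem:gap}
Let $\Q$ be generic. There is an element $G_T$ of the Hecke--von Neumann algebra of $W_T$ with $\Delta_TG_T=G_T\Delta_T=1-a_T$. If $T$ is summable, every function of finite energy on $W_T$ lies in $L^2(W_T)$.
\end{lemma}
\begin{proof}
We may assume $T=S$. Suppose first that $W(\lambda\Q)<\infty$ with $\lambda>1$. Let $v_0=1,\dots,v_n=v$ be the prefixes of a reduced word for $v$. By Cauchy--Schwarz,
$$|\phi(v)-\phi(1)|^2\leq\frac{\lambda}{\lambda-1}\sum_{i=1}^n\lambda^{n-i}|\phi(v_i)-\phi(v_{i-1})|^2.$$
Multiply by $q_v=q_{v_i}q_{v_i^{-1}v}$ and sum over $v$. This gives $\|\phi-\phi(1)\|^2\leq\frac\lambda{\lambda-1}W(\lambda\Q)\mathcal E_S(\phi)$, which proves both assertions.

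Now suppose that $W(\lambda\Q)=\infty$ with $\lambda<1$ and that $\Delta_S$ is not invertible. We use a shadow argument in the style of Patterson and Sullivan. Take unit vectors $\phi_i$ with $\langle\Delta_S\phi_i,\phi_i\rangle\to0$, and let $m(E)$ be the limit of $\sum_{w\in E}q_w\phi_i(w)^2$ along a nonprincipal ultrafilter. Then $m$ is a finitely additive probability measure on $W$, and $m(sE)=q_sm(E)$ for $E\subseteq H_s^+$. Hence translates of null sets are null, and
$$m(wN_w)=q_wm(N_w),\qquad\text{where }N_w=\{u\mid l(wu)=l(w)+l(u)\}.$$

For any $u$, the Demazure product of $w$ and $u$ lies in $wN_w$ and equals $gu$ for a subword $g$ of a fixed reduced word for $w$. So finitely many translates of $N_w$ cover $W$, and $m(N_w)>0$. Also $N_w$ is the intersection of the $H^+$ over the elementary walls separating $1$ from $w^{-1}$, so only finitely many sets $N_w$ occur. Therefore $m(wN_w)\geq\kappa q_w$ for some $\kappa>0$ independent of $w$.

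Choose a torsion-free normal subgroup of finite index $M$ in $W$. Distinct reflections in the same coset have a product of infinite order, so their walls do not cross. Thus the walls separating $1$ from a chamber $v$ form at most $M$ nested chains. If $v\in wN_w$, the walls separating $1$ from $w$ form an initial segment of each chain, and they determine $w$. So $v$ lies in $wN_w$ for at most $(n+1)^M$ elements $w$ of length $n$. It follows that $\kappa\sum_{l(w)=n}q_w\leq(n+1)^M$, contradicting $W(\lambda\Q)=\infty$.
\end{proof}

\section{The compactified complex}
Throughout this section $\Q$ is generic.

\subsection{Construction.} Let $D$ be the space of functions of finite energy on $W$. It is preserved by left translation. Call $T$ \emph{tame} if for each $f\in D$ there is a right $W_T$-invariant function $f_T$ with $f-f_T\in L^2$.

\begin{lemma}\label{lem:tame}
If $f|_{W_T}\in\R+L^2(W_T)$ for every $f\in D$, then $T$ is tame. In particular, summable subsets and rigid subsets are tame.
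\end{lemma}
\begin{proof}
Let $u$ be shortest in $uW_T$, and put $\phi_u(w)=f(uw)$ for $w\in W_T$. By the hypothesis and Lemma \ref{lem:gap}, there is a constant $c_u$ with $\|\phi_u-c_u\|^2\leq\kappa\,\mathcal E_T(\phi_u)$, where $\kappa$ is independent of $u$. Multiplying by $q_u$ and summing over $u$ shows that $T$ is tame.

Summable subsets satisfy the hypothesis by Lemma \ref{lem:gap}. If $T$ is rigid, the coboundaries of elements of $L^2(W_T)$ are dense in the weighted $1$-cocycles of the Coxeter cellulation, and they form a closed subspace by Lemma \ref{lem:gap}. So $d(f|_{W_T})$ is one of them.
\end{proof}

A family of non-summable subsets is \emph{thin} if any two members have summable intersection. Let $\cC$ be the family of maximal non-summable tame subsets. It is thin. Indeed, if $T,T'$ are tame and $T\cap T'$ is not summable, then $f_T-f_{T'}\in A_{T\cap T'}=0$, so $T\cup T'$ is tame. We will see in Section 4 that $\cC$ is the family of clusters.

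Let $\cV$ consist of the summable subsets and the members of $\cC$. Let $P$ be the simplex with one vertex $v_U$ for each $U\in\cV$. For a face $\sigma$ of $P$ put $S(\sigma)=\bigcap_{v_U\in\sigma}U$. This set is summable if $\dim\sigma\geq1$.

Set $V=\bigsqcup_{U\in\cV}W/W_U$, and identify $v_U$ with the coset $W_U$. The \emph{vertices of a chamber} $c$ are the cosets $cv_U$. A function $f$ on $V$ is a family $(f_U)$ of right $W_U$-invariant functions on $W$. Write $\osc_cf$ for its oscillation on the vertices of $c$, and define
$$\cD=\Big\{f:V\to\R\ \Big|\ \sum_{c\in W}q_c(\osc_cf)^2<\infty\Big\}.$$
Since the members of $\cV$ are tame, $f\mapsto f_\emptyset$ maps $\cD$ onto $D$. The space $\cD$ is preserved by left translation, by the left Hecke action, and by composition with Lipschitz functions. Its bounded elements form an algebra $\D$.

Let $\ol V$ be the spectrum of the uniform closure of $\D$. It is a compact $W$-space, and we use the same symbol for a vertex and its image in $\ol V$. By approximation and truncation, any two disjoint closed subsets are separated by a function in $\D$ with values in $[0,1]$, equal to $0$ on one and $1$ on the other.

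For a set $\Omega$ of chambers, let $\ol\Omega\subseteq\ol V$ be the closure of the set of their vertices. A point $\xi\in\ol V$ \emph{lies on} a wall $H$ if $\xi\in\ol{H^+}\cap\ol{H^-}$. We say that $H$ \emph{separates} $\xi$ from a chamber $c$ if $\xi$ is not in the closure of the half-space containing $c$.

\subsection{Intersections of walls.}

\begin{lemma}\label{lem:onwall}
Suppose that $\xi$ lies on $H_s$ for all $s\in T$. Then $W_T$ fixes $\xi$. If $g\in\D$ and $|g|\leq|\sum_{s\in T}(1-a_s)f_s|$ with $f_s\in\cD$, then $g(\xi)=0$.
\end{lemma}
\begin{proof}
A vertex belongs to chambers on both sides of $H_s$ exactly when $s$ fixes it. Suppose $y\in\D$ vanishes at all such vertices. Restricting $y$ to each side and extending by zero writes it as a sum of two elements of $\D$, each vanishing on one half-space. So $y(\xi)=0$. Apply this to $y=f-f\circ s$ for $f\in\D$, and to $y=\min(|(1-a_s)f_s|,\sup|g|)$.
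\end{proof}

\begin{prop}\label{prop:walls}
\begin{enumerate}
\item If $T$ is not summable and $\xi$ lies on $H_s$ for all $s\in T$, then $\xi=v_C$ for some $C\in\cC$ containing $T$.
\item The point $v_U$ lies on $H_s$ if and only if $s\in U$. In particular, the vertices of $P$ are distinct in $\ol V$.
\item If no $H_s$ separates $\xi$ from $1$, then $\xi$ is a vertex of $P$.
\end{enumerate}
\end{prop}
\begin{proof}
The map $f\mapsto(f_U-f_\emptyset)_U$ embeds $\cD/\R$ in $(L^2)^\cV$. The image is closed, since $L^2$-convergence implies pointwise convergence. It is invariant under the left Hecke action, hence under $\cN$. By Lemma \ref{lem:gap}, for every $T$ and $f\in\cD$ there is $f'\in\cD$ with
\begin{equation}\label{eq:split}
[f]=a_T[f]+\Delta_T[f']\quad\text{in }\cD/\R.
\end{equation}

(1) Here $a_T=0$, so $f=c(f)+\Delta_Tf'$ for a constant $c(f)$. By Lemma \ref{lem:onwall}, the space $\sum_{s\in T}(1-a_s)\cD$ contains no nonzero constant. So $c$ is a well-defined linear functional vanishing on this space, and therefore $c(e_wf)=q_wc(f)$ for $w\in W_T$. The same lemma gives $c(f)=f(\xi)$ for bounded $f$.

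Let $\phi=f_\emptyset|_{W_T}$, so that $\phi\Delta_T\in L^2(W_T)$, and put $\mathsf Hf=\phi-(\phi\Delta_T)G_T$. Then $(\mathsf Hf)\Delta_T=0$ and $\mathsf H1=1$, and $\mathsf H$ commutes with the left action of $e_w$ for $w\in W_T$. Every function $\psi$ on $W_T$ satisfies $(\Delta_T\psi)(1)=(\psi\Delta_T)(1)$. Hence
$$(\mathsf Hf)(1)=c(f)+(\Delta_T\mathsf Hf')(1)=c(f).$$
Applying this to $e_wf$ gives $(\mathsf Hf)(w^{-1})=c(f)$ for all $w\in W_T$. So $\phi-c(f)\in L^2(W_T)$, and $T$ is tame by Lemma \ref{lem:tame}.

Let $C\in\cC$ contain $T$. We also have $\phi-f(v_C)\in L^2(W_T)$. As $T$ is not summable, $f(v_C)=c(f)$ for all $f$, and so $\xi=v_C$.

(2) If $s\in U$, then $v_U$ is a vertex of both $1$ and $s$. Let $s\notin U$. If $U$ is summable, the indicator function of $v_U$ is in $\D$ and vanishes on $\ol{H_s^-}$. If $U\in\cC$, apply (1) to $U\cup\{s\}$ and use maximality.

(3) Let $T$ be the set of $s$ such that $\xi$ lies on $H_s$. By (1) we may assume that $T$ is summable. Suppose $\xi$ is not a vertex of $P$. Since $\Omega_T\subseteq\{1\}\cup\bigcup_{s\notin T}H_s^-$, we have $\xi\notin\ol{\Omega_T}$. Choose a finite set $B\subseteq W_T$ with $\sum_{w\in B}q_w\geq W_T(\Q)/2$. As $W_T$ fixes $\xi$, we have $\xi\notin\ol{B\Omega_T}$. Take $f\in\D$ with values in $[0,1]$, equal to $1$ at $\xi$ and to $0$ on $\ol{B\Omega_T}$.

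Apply \eqref{eq:average} to each $f_U$. By \eqref{eq:deodhar} this defines a function $a_Tf$ on $V$. It lies in $\D$, represents $a_T[f]$, and satisfies $a_Tf\leq1/2$. By \eqref{eq:split}, $f-a_Tf=c+\Delta_Tf'$ for a constant $c$. Now $f'_\emptyset|_{W_T}\in L^2(W_T)$ by Lemma \ref{lem:gap}, so taking the weighted mean over $W_T$ gives $c=0$. Thus Lemma \ref{lem:onwall} applies to $g=\max(f-1/2,0)$. But $g(\xi)=1/2$, a contradiction.
\end{proof}

\subsection{The complexes $Y_T$.} A point $\xi$ is \emph{compatible} with a chamber $c$ if no elementary wall separates them. The vertices of $c$ are compatible with $c$. Let $Y_T$ be the abstract simplicial complex whose simplices are the finite subsets of $\ol{\Omega_T}$ compatible with a common chamber of $\Omega_T$.

\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item Every point of $\ol{\Omega_T}$ is a vertex of $Y_T$, and $Y_T$ is contractible.
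\item Let $U\subseteq T$ and $w\in W_T\cap\Omega_U$. Then $w\Omega_T\subseteq\Omega_U$. If $\xi\in\ol{\Omega_T}$ is compatible with $c\in\Omega_T$, then $w\xi$ is compatible with $wc$. Hence $wY_T\subseteq Y_U$.
\item The points compatible with $1$ are the vertices of $P$. If $\sigma$ is a face of $P$ with $S(\sigma)\subseteq T$, then $1$ is the only chamber of $\Omega_T$ compatible with all the vertices of $\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A point $\xi\in\ol{\Omega_T}$ has a neighborhood missing every $\ol{H^\pm}$ that has $H$ elementary and does not contain $\xi$. This neighborhood contains a vertex of some $c\in\Omega_T$, and $c$ is compatible with $\xi$.

Let $O$ be the open convex part of the interior of the Tits cone on which the simple roots of $T$ are positive. Let $O_\xi\subseteq O$ consist of the points strictly on the same side as $\xi$ of each elementary wall on which $\xi$ does not lie. These sets are open and convex. Finitely many of them meet exactly when they contain a common open chamber, so their nerve is $Y_T$. A point of $O$ lies in an open face of some $c\in\Omega_T$, of spherical type $U$, and it then belongs to $O_{cv_U}$. So the sets cover $O$, and the nerve theorem applies.

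(2) The first claim holds because lengths add. Suppose an elementary wall $H$ separates $w\xi$ from $wc$. Then $H_1=w^{-1}H$ separates $\xi$ from $c$. Since $\xi\in\ol{\Omega_T}$, it separates two chambers of $\Omega_T$. So $H_1$ is not a wall of $W_T$, and $wH_1^-=H^-$.

If $H_1^-\subseteq H_2^-$, then $H_2^-$ meets $\Omega_T$, so $H_2$ is not a wall of $W_T$ either. Hence $H^-\subseteq wH_2^-=(wH_2)^-$, which forces $H_2=H_1$. Thus $H_1$ is elementary, contradicting the compatibility of $\xi$ and $c$.

(3) The first claim is Proposition \ref{prop:walls}(3). For each $s\notin T$, some vertex $v_U$ of $\sigma$ has $s\notin U$. By Proposition \ref{prop:walls}(2), every chamber compatible with $v_U$ lies in $H_s^+$. Finally, $\bigcap_{s\in S}H_s^+=\{1\}$.
\end{proof}

Let $\sigma$ be an oriented face of $P$ with $S(\sigma)\subseteq T$, and let $\delta_\sigma$ be its indicator cochain on $Y_T$. By Lemma \ref{lem:Y}(3), every simplex of $Y_T$ containing $\sigma$ is a face of $P$. So, with the usual incidence numbers,
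\begin{equation}\label{eq:ddelta}
d\delta_\sigma=\sum_{\tau\subseteq P}[\tau:\sigma]\,\delta_\tau\quad\text{on }Y_T.
\end{equation}

\begin{lemma}\label{lem:partition}
There are $p_1,\dots,p_m\in\ol{\Omega_T}$ and $f_1,\dots,f_m\in\D$, with values in $[0,1]$, such that:
\begin{enumerate}
\item $\max_jf_j>1/2$ on $\ol{\Omega_T}$;
\item if $f_j(\xi)>0$, then every chamber compatible with $\xi$ is compatible with $p_j$;
\item the list begins with the vertices of $P$, and $f_i(p_j)=\delta_{ij}$ for these indices.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $p\in\ol{\Omega_T}$ choose a function equal to $1$ at $p$ and to $0$ on every $\ol{H^\pm}$ that has $H$ elementary and does not contain $p$. Require also that it vanish at the vertices of $P$ other than $p$. It satisfies (2). Now use compactness.
\end{proof}

\section{Weighted $L^2$-(co)homology}

\subsection{Coning off a thin family.} In this subsection $\cC$ is any thin family, with $\cV$, $P$ and $S(\sigma)$ defined from it as before. Consider the complex
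$$E^k=\bigoplus_{\sigma\subseteq P,\ \dim\sigma=k}A_{S(\sigma)},\qquad(dz)_\tau=\sum_\sigma[\tau:\sigma]z_\sigma.$$
For $T\subseteq S$ let $B^j(T)=\bigoplus A_{U_0}$, summed over the chains $U_0\subsetneq\dots\subsetneq U_j$ of spherical subsets of $T$, with the simplicial coboundary. Up to rescaling the summands, this is the weighted cochain complex of the Davis complex of $W_T$, induced up to $W$. Thus $\dim H^j(B(T))=b_j(T)$ and $H^0(B(T))=A_T$.

\begin{lemma}\label{lem:sequence}
There is a weakly exact sequence
$$0\to H^1(E)\to H^1(B(S))\to\bigoplus_{C\in\cC}H^1(B(C))\to H^2(E)\to H^2(B(S))\to\cdots,$$
in which the maps to $H^k(B(C))$ are restrictions. The Euler characteristic of $E$ is $\chi_\Q(S)-\sum_{C\in\cC}\chi_\Q(C)$.
\end{lemma}
\begin{proof}
Form the double complex $\bigoplus_{\sigma\subseteq P}B^*(S(\sigma))$. A given chain of spherical subsets occurs for precisely the faces of a nonempty subsimplex of $P$. So the total complex has the cohomology of $B(S)$.

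The inclusions $A_{S(\sigma)}\subseteq B^0(S(\sigma))$ make $E$ a subcomplex. Since $A_C=0$, the quotient maps onto $\bigoplus_CB(C)$. The kernel of this map is filtered by the complexes $B(S(\sigma))/A_{S(\sigma)}$ with $S(\sigma)$ summable, and these have no cohomology by Theorem \ref{thm:known}(1). Both statements follow from the long exact sequence, because $H^0(B(C))=0$.
\end{proof}

\subsection{Cochains of finite energy.} We return to generic $\Q$ and to the family $\cC$ of Section 3. Our goal is to contract $E$ in degrees $\geq2$, using a variant of Alexander--Spanier cochains.

Let $\cL^k_T$ consist of the bounded functions $\omega$ on $(\ol{\Omega_T})^{k+1}$ with the following property. There is a function $g$ on $\Omega_T$ with $\sum q_cg(c)^2<\infty$ such that, for each $c\in\Omega_T$, moving one argument between two vertices of $c$ changes $\omega$ by at most $g(c)$. The $\cL_T^k$ are algebras, and $\cL_T^0$ contains the restrictions of elements of $\D$. They are stable under permuting the arguments, freezing an argument, and adding a dummy argument.

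We regard cochains on $Y_T$ as alternating functions of tuples that span a simplex. Let $\cA^k_T$ be the space of $k$-cochains which extend to an element of $\cL_T^k$. The extension can be chosen alternating, and $\cA_T^*$ is a subcomplex of $C^*(Y_T)$.

\begin{lemma}\label{lem:exact}
Every cocycle in $\cA_T^k$, $k\geq1$, is the coboundary of an element of $\cA_T^{k-1}$. Moreover, $\delta_\sigma\in\cA_T^*$ whenever $S(\sigma)\subseteq T$.
\end{lemma}
\begin{proof}
Use the notation of Lemma \ref{lem:partition}. The functions $\psi_j=f_j/\max(1/2,\sum_if_i)$ belong to $\D$ and sum to $1$ on $\ol{\Omega_T}$. Let $\pi x$ be the formal combination $\sum_j\psi_j(x)p_j$, and evaluate cochains multilinearly on such combinations. For a cocycle $\omega\in\cA^k_T$ put
$$\eta(x_0,\dots,x_{k-1})=\sum_{i=0}^{k-1}(-1)^i\omega(x_0,\dots,x_i,\pi x_i,\dots,\pi x_{k-1}).$$
If the $x_i$ are compatible with a chamber, then so are all the $p_j$ that occur with nonzero coefficient. The prism identity therefore gives $\pi^*\omega-\omega=d\eta$ on $Y_T$.

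Since $Y_T$ is contractible, $\omega=d\theta$ for some cochain $\theta$. Hence $\omega=d(\pi^*\theta-\eta)$. Now $\pi^*\theta$ is a finite linear combination of products $\prod_i\psi_{j_i}(x_i)$. Likewise $\eta$ is a finite sum of products of the $\psi_j$ with copies of $\omega$ in which some arguments are frozen. So both extend to $\cL^{k-1}_T$. Antisymmetrization commutes with $d$, and this proves the first claim.

For $\sigma=(p_{j_0},\dots,p_{j_k})$ consider $\det(f_{j_a}(x_b))\in\cL_T^k$. Suppose it is nonzero on a tuple compatible with $c\in\Omega_T$. Then every $p_{j_a}$ is compatible with $c$. By Lemma \ref{lem:Y}(3), $c=1$ and the $x_b$ are vertices of $P$. So the determinant restricts to $\delta_\sigma$ on $Y_T$.
\end{proof}

For $U\subseteq T$ with $T$ summable, Lemma \ref{lem:Y}(2) lets us define a \emph{transfer}
$$t_{T,U}:\cA^*_U\to\cA_T^*,\qquad(t_{T,U}\omega)(x)=\sum_{w\in W_T\cap\Omega_U}q_w\,\omega(wx).$$
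The image does lie in $\cA_T^*$. If $g$ controls $\omega$, then $g'(c)=\sum_wq_wg(wc)$ controls $t_{T,U}\omega$, and Cauchy--Schwarz gives
$$\sum_{c\in\Omega_T}q_cg'(c)^2\leq W_T(\Q)\sum_{w,c}q_{wc}\,g(wc)^2<\infty.$$
Transfers are chain maps. Unique factorization of shortest coset representatives gives $t_{T,U}t_{U,U'}=t_{T,U'}$. We also have
\begin{equation}\label{eq:tdelta}
t_{T,U}\delta_\tau=\delta_\tau\qquad\text{if }S(\tau)\subseteq U.
\end{equation}
Indeed, if $x$ is compatible with $c\in\Omega_T$ and $wx$ spans $\tau$, then $wc=1$ by Lemma \ref{lem:Y}(2),(3). So only $w=1$ contributes.

For summable $T$ and $k\geq1$, define $\epsilon_T:\cA_T^k\to E^k$ by
$$(\epsilon_T\omega)_\tau(u)=\omega(\rho_T(u)\tau)/W_T(\Q).$$
This function of $u$ is right $W_{S(\tau)}$-invariant by \eqref{eq:deodhar}. It is in $L^2$ because $T$ is summable and $|\omega(c\tau)|\leq g(c)$. For the last inequality, move the second argument to the first and use alternation; this is where $k\geq1$ is needed.

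The map $\epsilon_T$ commutes with $d$. Write each element of $W_T$ as $w'w$ with $w'\in W_U$ and $w\in W_T\cap\Omega_U$. Then \eqref{eq:average} gives
\begin{equation}\label{eq:eval}
\epsilon_T\,t_{T,U}=a_T\,\epsilon_U.
\end{equation}
By Lemma \ref{lem:Y}(3), the cochain $\mathbf e_\sigma=\epsilon_{S(\sigma)}\delta_\sigma$ has entry $a_{S(\sigma)}$ at $\sigma$ and is zero elsewhere.

\begin{prop}\label{prop:vanish}
$H^k(E)=0$ for $k\geq2$.
\end{prop}
\begin{proof}
For each face $\sigma$ of $P$ of dimension $k\geq2$ we construct $h_\sigma\in\cA^{k-1}_{S(\sigma)}$ with
\begin{equation}\label{eq:homotopy}
\delta_\sigma=dh_\sigma+\sum_\tau[\tau:\sigma]\,t_{S(\sigma),S(\tau)}h_\tau,
\end{equation}
by downward induction on $k$. Suppose the $h_\tau$ are defined in higher dimensions. Using \eqref{eq:ddelta}, \eqref{eq:tdelta} and \eqref{eq:homotopy} for the $\tau$, we obtain
$$d\Big(\delta_\sigma-\sum_\tau[\tau:\sigma]\,t_{S(\sigma),S(\tau)}h_\tau\Big)=\sum_{\tau,\upsilon}[\upsilon:\tau][\tau:\sigma]\,t_{S(\sigma),S(\upsilon)}h_\upsilon=0.$$
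So Lemma \ref{lem:exact} provides $h_\sigma$.

Put $\mathbf h_\sigma=\epsilon_{S(\sigma)}h_\sigma\in E^{k-1}$. By \eqref{eq:eval} and \eqref{eq:homotopy},
$$\mathbf e_\sigma=d\mathbf h_\sigma+\sum_\tau[\tau:\sigma]\,a_{S(\sigma)}\mathbf h_\tau.$$
Let $z\in E^k$ be a cocycle whose entries lie in $\cN$. Since $z_\sigma a_{S(\sigma)}=z_\sigma$,
$$z=\sum_\sigma z_\sigma\mathbf e_\sigma=d\Big(\sum_\sigma z_\sigma\mathbf h_\sigma\Big)+\sum_\tau(dz)_\tau\mathbf h_\tau=d\Big(\sum_\sigma z_\sigma\mathbf h_\sigma\Big).$$
The orthogonal projection onto the cocycles is right multiplication by a matrix over $\cN$. So such $z$ are dense among all cocycles, and the reduced cohomology vanishes.
\end{proof}

\subsection{The decomposition.}

\begin{theorem}\label{thm:decomp}
For every $\Q$ the clusters form a thin family, and
$$b_k(S)=\sum_C b_k(C)\quad(k\geq2),\qquad b_1(S)=b_0(S)+\sum_C\chi_\Q(C)-\chi_\Q(S),$$
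where $C$ runs over the clusters. For generic $\Q$, the clusters are the members of the family $\cC$ of Section 3.
\end{theorem}
\begin{proof}
We first prove thinness. Let $Z(T)$ be the module of weighted $1$-cocycles on the Coxeter cellulation for $W_T$, induced up to $W$. Its dimension is $1-b_0(T)+b_1(T)$. Suppose that $T,T'$ are rigid and $T\cap T'$ is not summable. The image of $Z(T')\to Z(T\cap T')$ contains the coboundaries, whose closure has dimension $1=\dim Z(T')$. So this restriction is injective, and hence so is $Z(T\cup T')\to Z(T)$. Thus $T\cup T'$ is rigid. It follows that the clusters form a thin family and that each rigid subset lies in exactly one cluster.

Now let $\Q$ be generic and $C\in\cC$. As $\Sigma_L$ is contractible, a cocycle in $B^1(S)$ is the coboundary of a function $(F_U)$ on the spherical cosets, with $F_U-F_\emptyset\in L^2$ and $f=F_\emptyset\in D$. Its restriction to $B^1(C)$ is the coboundary of $(F_U-f_C)_{U\subseteq C}\in B^0(C)$. So $H^1(B(S))\to H^1(B(C))$ is zero.

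Lemma \ref{lem:sequence} and Proposition \ref{prop:vanish} now give $b_1(C)=0$ for all $C\in\cC$, and $b_k(S)=\sum_{C\in\cC}b_k(C)$ for $k\geq2$. Since rigid subsets are tame, $\cC$ is the family of clusters.

For arbitrary $\Q$, choose $\lambda_i\to1$ so that the $\lambda_i\Q$ are generic and all have the same rigid subsets. Let $\cC'$ be their family of clusters. By continuity, each member of $\cC'$ is rigid at $\Q$, so it lies in a unique $\Q$-cluster. Consequently the $\lambda_i\Q$-clusters of $(W_C,C)$, for a $\Q$-cluster $C$, are the members of $\cC'$ contained in $C$. Apply the generic case to $S$ and to each $C$, and let $i\to\infty$. For $k\geq2$ we obtain, at $\Q$,
$$b_k(S)=\sum_{C'\in\cC'}b_k(C')=\sum_Cb_k(C).$$
The formula for $b_1$ follows from Theorem \ref{thm:known}(2).
\end{proof}

\section{Computations}

\subsection{The first Betti number.} We keep the definition of an admissible family from the introduction.

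\begin{prop}\label{prop:admissible}
If $\Q>\one$, the clusters form an admissible family.
\end{prop}
\begin{proof}
Their pairwise intersections are spherical by Theorem \ref{thm:decomp}. Fix a field $\F$ and $J\subseteq S$, and put $T=S-J$. Let $P^J$ be the union of the faces $\sigma$ of $P$ with $S(\sigma)\cap J\neq\emptyset$. It is covered by the simplices spanned by $\{v_U\mid s\in U\}$, for $s\in J$, and the nerve of this cover is the full subcomplex of $L_\cC$ on $J$. So it suffices to show that $\gamma(z)=0$ for every relative $k$-cocycle $\gamma$ and relative $k$-cycle $z$ of $(P,P^J)$ over $\F$, when $k\geq3$.

By \eqref{eq:ddelta}, $\omega=\sum\gamma(\sigma)\delta_\sigma$ is a cocycle on $Y_T$. Hence $\omega=d\theta$ for some $\F$-valued cochain $\theta$.

Take $p_j$ and $f_j$ as in Lemma \ref{lem:partition}, and choose thresholds $r_j\in(0,1/2)$ independently and uniformly at random. Define $\pi(\xi)=p_j$, where $j$ is least with $f_j(\xi)>r_j$. Then $\pi$ preserves compatibility with every chamber, so it is a simplicial self-map of $Y_T$, and it fixes the vertices of $P$. If $\pi$ takes a simplex onto a face $\sigma$ of $P$ with $S(\sigma)\subseteq T$, then that simplex lies in $P$ by Lemma \ref{lem:Y}(3). Therefore $\omega=\pi^*\omega=d\pi^*\theta$.

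Suppose $\pi$ takes three values on the vertices of a chamber $c\in\Omega_T$. Then for at least two indices $j$, the threshold $r_j$ lies between the extreme values of $f_j$ on these vertices. This has probability at most $4(\sum_j\osc_cf_j)^2$, which is summable over $c$ because $q_c\geq1$. By Borel--Cantelli we can fix the thresholds so that it happens for only finitely many $c$. Since $\theta$ has degree $k-1\geq2$, the cochain $\pi^*\theta$ then vanishes on the simplices of all but finitely many chambers.

We finish with the alternating sum used in Davis's computation of $H_c^*(\Sigma_L)$ \cite[Chapter 8]{Davis}. We have $W_J\subseteq\Omega_T$, and $\omega(wz)=0$ for $1\neq w\in W_J$ by Lemma \ref{lem:Y}(3). So
$$\gamma(z)=\sum_{w\in W_J}(-1)^{l(w)}\omega(wz)=\sum_{w\in W_J}(-1)^{l(w)}(\pi^*\theta)(w\,\partial z).$$
Each simplex $\tau$ of $\partial z$ is fixed by some $s\in J$. Only finitely many of the terms $(\pi^*\theta)(w\tau)$ are nonzero, and those for $w$ and $ws$ cancel. Hence $\gamma(z)=0$.
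\end{proof}

\begin{theorem}\label{thm:formula}
If $W$ is infinite and $\Q\geq\one$, then
$$L^2_\Q b_1(\Sigma_L)=\max_{\cC\ \mathrm{admissible}}\Big(\sum_{C\in\cC}\chi_\Q(C)-\chi_\Q(S)\Big).$$
\end{theorem}
\begin{proof}
Both sides are continuous in $\Q$, so we may assume $\Q>\one$. By Theorem \ref{thm:decomp} and Proposition \ref{prop:admissible}, the left side is the term of the maximum given by the clusters. It remains to show that it is at least the term given by any admissible family $\cC$.

Let $N$ be a complex whose full subcomplexes $N_J$ have no homology in degree $\geq2$. The link of a vertex $s$ has the same property, by the exact sequence
$$H_{j+1}(N_{J\cup\{s\}})\to H_j(\mathrm{Lk}(s)_J)\to H_j(N_J).$$
By iteration, no link in $L_\cC$ has homology in degree $\geq2$.

Filter the complex $E$ associated to $\cC$ by the cardinality of $S(\sigma)$. The subquotients are sums of complexes $A_T\otimes C^*(P_T,P_{>T})$ with $T$ spherical. Here $P_T$ is the simplex spanned by the $v_U$ with $U\supseteq T$, and $P_{>T}=\bigcup_{s\notin T}P_{T\cup\{s\}}$. The nerve of this cover of $P_{>T}$ is the link of $T$ in $L_\cC$. So the subquotients, and hence $E$, have no cohomology in degree $\geq3$. By Lemma \ref{lem:sequence},
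$$b_1(S)\geq\dim H^1(E)\geq-\chi(E)=\sum_{C\in\cC}\chi_\Q(C)-\chi_\Q(S).\qedhere$$
\end{proof}

To test admissibility, write $L_C$ for the full subcomplex of $L$ on $C$. The simplices added to $L$ meet one another only inside $L$. So for $j\geq2$ the sequence of the pair $(L_\cC,L)$ reads
\begin{equation}\label{eq:pair}
\bigoplus_CH_j(L_C)\to H_j(L)\to H_j(L_\cC)\to\bigoplus_CH_{j-1}(L_C)\to H_{j-1}(L).
\end{equation}
The same sequence exists for every full subcomplex.

\subsection{Nerves of dimension one.} Let $L$ be a graph. By \eqref{eq:pair}, a family of non-spherical subsets is admissible exactly when both of the following hold:
\begin{itemize}
\item any two members meet in an edge, a vertex or the empty set;
\item the cycle spaces of the graphs $L_C$ are linearly independent over every field.
\end{itemize}

\begin{cor}\label{cor:graph}
Suppose that $L$ is a graph and $W$ is infinite.
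\begin{enumerate}
\item If $\Q\geq\one$, then $b_2(S)=\max_\cC\sum_{C\in\cC}\chi_\Q(C)$ over the admissible families, and $b_1(S)=b_2(S)-\chi_\Q(S)$.
\item For any $\Q$, we have $b_2(S)=0$ if and only if $\chi_\Q(T)\leq0$ for every non-summable $T\subseteq S$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) restates Theorem \ref{thm:formula}. For (2), Theorem \ref{thm:decomp} shows that $b_2(S)$ is the sum of $\chi_\Q(C)$ over the clusters, which gives one implication. Conversely, cycles of top degree inject, so $\chi_\Q(T)\leq b_2(T)\leq b_2(S)$ for non-summable $T$.
\end{proof}

The case $\Q=\one$ of part (2) is due to \cite{JL,FLS}.

\begin{remark}\label{rem:recover}
We recover the first main theorem of \cite{M1}. Let the graph $L$ be the one-skeleton of a cellulated generalized homology $n$-sphere, $n\geq2$. Suppose that $\Q>\one$ and that the vertex set of each $2$-cell is rigid. Euclidean cells are rigid by \cite[Corollary 14.5]{DDJO}.

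Each $2$-cell lies in a unique cluster. The boundaries of the faces of a $3$-cell sum to zero mod $2$, and no nonempty proper subcollection does. By independence of the cycle spaces, these faces lie in a single cluster. If $n=2$, use the faces of the whole sphere instead. If $n\geq3$, any two $3$-cells are joined by a chain of $3$-cells sharing $2$-cells. In either case $S$ is a cluster, so $b_1(S)=0$. For Euclidean cells this extends to $\Q\geq\one$ by continuity.
\end{remark}

The following corollary was proved for $m=3$ in \cite{M1}.

\begin{cor}
Let $L$ be the complete graph on $n\geq3$ vertices with all labels equal to $m\geq3$, and let every $q_s$ equal $q\geq1$. Then $b_1(S)=\max(0,-\chi)$ and $b_2(S)=\max(0,\chi)$, where
$$\chi=1-\frac{nq}{1+q}+\binom n2\frac{q^m}{(1+q)(1+q+\dots+q^{m-1})}.$$
\end{cor}
\begin{proof}
By continuity assume $q>1$. The family of clusters is admissible and invariant under all permutations of $S$. The family of all $j$-element subsets is not admissible for $3\leq j<n$: for $j\geq4$ two members share a triangle, and for $j=3$ the four triangles on any four vertices are dependent. So either $S$ is rigid or there are no clusters. In the first case $b_1(S)=0$, and in the second $b_2(S)=0$.
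\end{proof}

\subsection{The Weighted Singer Conjecture.} By a \emph{closed pseudomanifold} we mean a pure, strongly connected simplicial complex in which every face of codimension one lies in exactly two top simplices.

\begin{theorem}\label{thm:pseudo}
If $L$ is a closed pseudomanifold of dimension at least $2$ and $\Q\geq\one$, then $L^2_\Q b_1(\Sigma_L)=0$.
\end{theorem}
\begin{proof}
Let $j=\dim L$ and let $\cC$ be admissible. We have $H_j(L;\F_2)\neq0$, so by \eqref{eq:pair} some $C\in\cC$ has $H_j(L_C;\F_2)\neq0$. No proper subcomplex of $L$ carries a nonzero $j$-cycle, so $C=S$. Thus $\{S\}$ is the only admissible family, and Theorem \ref{thm:formula} gives $0$.
\end{proof}

The Weighted Singer Conjecture \cite{DDJO} asserts that if $L$ triangulates $S^{n-1}$ and $\Q\leq\one$, then $b_k(S)=0$ for $k>n/2$. For $n\leq4$ it was proved for right-angled groups in \cite{DDJO}, and for $\Q=\one$ in \cite{OS}. Mogilski \cite{M2} proved it for $n=3$ apart from the nine L\'anner groups, and for $n=4$ when some vertex link is full and not dual to a hyperbolic simplex. See also \cite{MS}.

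\begin{cor}\label{cor:singer}
If $L$ triangulates $S^{n-1}$ with $n\geq3$ and $\Q\leq\one$, then $L^2_\Q b_k(\Sigma_L)=0$ for $k\geq n-1$. In particular, the Weighted Singer Conjecture holds for $n=3$ and $n=4$.
\end{cor}
\begin{proof}
Weighted Poincar\'e duality \cite{Dymara,DDJO} gives $L^2_\Q b_k(\Sigma_L)=L^2_{\Q^{-1}}b_{n-k}(\Sigma_L)$. Apply Theorems \ref{thm:known}(1) and \ref{thm:pseudo}.
\end{proof}

\subsection{Surfaces.} For right-angled groups, the next statement was known for the sphere \cite{DO}, and for the torus and the projective plane \cite{AOS}.

\begin{cor}\label{cor:surface}
Suppose that $L$ triangulates a closed connected surface and $\Q=\one$. Then the $L^2$-homology of $\Sigma_L$ is concentrated in degree $2$. If $W$ is right-angled, then $b_2(S)=1-\chi(L)/2$, which is the genus when $L$ is orientable.
\end{cor}
\begin{proof}
We have $b_0(S)=b_1(S)=0$ by Theorems \ref{thm:known}(1) and \ref{thm:pseudo}. In the Coxeter cellulation each $2$-cell lies in exactly two $3$-cells, and any two $3$-cells are joined by a chain of such adjacencies. So a $3$-cycle has constant absolute value on infinitely many cells, and it is square summable only if it is zero. Hence $b_2(S)=\chi_\one(S)$.

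Suppose $W$ is right-angled and $L$ has $v$ vertices, $e$ edges and $t$ triangles. Then \eqref{eq:chi} and $2e=3t$ give
$$\chi_\one(S)=1-\frac v2+\frac e4-\frac t8=1-\frac{\chi(L)}2.\qedhere$$
\end{proof}

\end{document}
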